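\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\lt}{\langle t\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\def\al{\alpha}
\def\ep{\varepsilon}
\def\om{\omega}
\def\Om{\Omega}
\def\vt{\vartheta}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Blow-up for inviscid second grade fluids]{Blow-up of smooth inviscid second grade fluids in every bounded domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the inviscid second grade fluid equations, or $\al$--Euler equations, with Dirichlet boundary conditions in an arbitrary smooth bounded domain of $\R^3$. We prove that there are $C^\infty$ initial velocities whose solutions blow up in finite time, without external force. These velocities are dense for the $H^2$ norm, and the time of blow-up can be arbitrarily short.
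\end{abstract}

\maketitle

\section{Introduction}

The velocity of an incompressible fluid of second grade obeys the system
\begin{equation}\label{maineq}
\partial_t (u-\al\Delta u)-\nu\Delta u+u\cdot\nabla(u-\al\Delta u)+\sum_j(u-\al\Delta u)_j\nabla u_j=-\nabla p,\qquad \dive u=0,
\end{equation}
with $\al>0$ and $\nu\geq0$, see \cite{DF}. We work in a smooth bounded domain $\Om\subset\R^3$ and prescribe
\begin{equation}\label{bc}
u\bigl|_{\partial\Om}=0,\qquad u\bigl|_{t=0}=u_0 .
\end{equation}
For $\nu=0$ these are the $\al$--Euler equations of \cite{HMR}, which describe the geodesics of an $H^1$ metric on the group of volume preserving diffeomorphisms.

The Cauchy theory can be summarized as follows.
\begin{itemize}
\item Regular solutions are global in the plane, and exist for a short time in dimension three \cite{CO,CG,MRS,Sh}.
\item They are global for axisymmetric flows without swirl \cite{BR,JNTX}.
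\item For $\nu>0$ they are global if the data are small compared to $\nu$ \cite{CG}. Busuioc \cite{Bu} proved that, for small $\al$, smallness of $\|u_0\|_{L^2}\|u_0\|_{H^1}/\nu^2$ is enough.
\end{itemize}
These works leave open whether a smooth three-dimensional solution can become singular. Hou and Li \cite{HL} gave continuation criteria for $\nu=0$. Breakdown is known for the compressible analogue of the system \cite{BPV} and for some artificial modifications of the Biot--Savart law \cite{Tao2}.

For the Euler equations, singularities were found by Elgindi \cite{El}, by Chen and Hou \cite{CH}, and through the layer method of C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ}. Blow-up from smooth data, without force or boundary, was obtained in 2026; see \cite{ABC,Zh} and the work of OpenAI discussed in \cite{ABC}. These last proofs amplify short waves. In \eqref{maineq} a short wave is essentially passive. Moreover, at small scales $\al\nabla u$ has the size of a circulation of $u-\al\Delta u$, and circulations are conserved. The fluid must therefore wind its potential vortex lines more and more times around smaller and smaller regions.

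Our purpose is to show that this does happen when $\nu=0$. Several ingredients of the proof are borrowed. The idea of a flow that builds a smaller and faster copy of itself is due to Tao \cite{Tao1}. Waves in a linear flow go back to Kelvin, Orr, and Craik and Criminale \cite{CC}. That homoclinic tangencies produce arbitrary dynamics on small balls is an idea of Turaev \cite{Tu}, and the generation of volume preserving maps by shears appears in \cite{An}. Our amplifier combines the Smale--Williams solenoid, that is the stretch-twist-fold map, with the alpha effect of dynamo theory \cite{ChG}. As in \cite{ABC}, smoothness of the datum comes from letting an order of approximation grow slowly along the cascade.

The results are stated in Section \ref{statement}. Section \ref{pulses} introduces the building blocks. In Section \ref{accel} we use them to accelerate a strain, and in Section \ref{control} to prescribe the flow near a particle. Section \ref{amplif} shows how this flow produces new building blocks from very small data. The proof is completed in Section \ref{final}.

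\section{Statement of the results}\label{statement}

We call a vector field \emph{admissible} if it belongs to $C^\infty(\overline\Om)$, is divergence free and vanishes on $\partial\Om$. Unless stated otherwise, $\nu=0$ and $\al>0$ is fixed. We first recall the local theory.

\begin{theorem}[see \cite{MRS,Sh}]\label{local}
An admissible $u_0$ generates a unique smooth solution of \eqref{maineq}--\eqref{bc} on a maximal interval $[0,T^*)$. For every $T$, the set of data with $T^*>T$ is open in $C^\infty$, and on this set the solution on $[0,T]$ depends continuously on $u_0$.
\end{theorem}

The transport estimates for $\curl(u-\al\Delta u)$ show that $\int_0^{T^*}\|\nabla u\|_{L^\infty}dt=\infty$ whenever $T^*<\infty$. Here is our main result.

\begin{theorem}\label{main}
Let $\Om\subset\R^3$ be a smooth bounded domain, $\al>0$ and $\nu=0$. For every admissible $\bar u_0$ and every $\ep_0>0$ there is an admissible $u_0$ such that
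\begin{equation*}
\|u_0-\bar u_0\|_{H^2}<\ep_0,\qquad T^*<\ep_0,\qquad \int_0^{T^*}\|\nabla u\|_{L^\infty}\,dt=\infty .
\end{equation*}
\end{theorem}

Since $cu(ct,x)$ is again a solution, the small data theorems of \cite{CG,Bu} have no inviscid counterpart.

\begin{corollary}
Every neighborhood of $0$ in $C^\infty(\overline\Om)$ contains admissible data whose solutions blow up in finite time.
\end{corollary}

A uniform bound on $\int_0^T\|\nabla u^\nu\|_{L^\infty}dt$ gives a uniform $H^3$ bound and allows one to let $\nu\to0$. So we also have the following consequence.

\begin{corollary}
Let $u_0$ be as in Theorem \ref{main} and let $T>T^*$. The solutions $u^\nu$ with viscosity $\nu$, datum $u_0$ and lifespan $T_\nu$ satisfy $\int_0^{\min(T,T_\nu)}\|\nabla u^\nu\|_{L^\infty}dt\to\infty$ as $\nu\to0$.
\end{corollary}

We do not prove blow-up for a fixed $\nu>0$. Our argument needs regions that remain exactly free of potential vorticity, and viscosity destroys them. The proof is by contradiction and does not describe the singularity.

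Let us explain its structure. The datum is a sum of \emph{generations} of small vortex structures, called \emph{pulses}. Generation $j$ has a large parameter $Q_j$. It first multiplies the strain at a marked particle by a power of $Q_j$. It then uses the time gained to impose a long prescribed sequence of deformations on a small ball around that particle. These deformations amplify circulations by a factor $N_j$, and turn data of size about $1/N_j$ into generation $j+1$. Each derivative of these data costs a fixed power of $Q_{j+1}$, whereas $\log N_j/\log Q_{j+1}\to\infty$. This is why the datum is smooth.

The pulses are defined in terms of the flow that they create. Sections \ref{pulses}--\ref{amplif} should thus be read as \emph{a priori} statements about a given smooth flow on a fixed interval $[0,T]$. The circle is closed by a fixed point argument. A constant is called \emph{absolute} if it does not depend on the generation or on the parameters $Q_j$, $N_j$.

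\section{Pulses}\label{pulses}

\subsection*{Kelvin's formula.}
We identify vector fields and $1$-forms. Let $\U v$ be the solution of
\begin{equation*}
u-\al\Delta u+\nabla p=\al v,\qquad \dive u=0,\qquad u\bigl|_{\partial\Om}=0,
\end{equation*}
and let $\D v=\nabla\U v$. The operator $\U$ vanishes on exact forms. The solution with datum $\U v_0$ is $\U v(t)$, where $v(t)$ is the form $v_0$ transported by the flow. Our $v_0$ will be a finite sum of \emph{pieces}. Each is transported by the full flow, and their \emph{gradients} $\D v(t)$ add up to $\nabla u$.

We use coordinates centered at a marked particle and subtract its velocity, so that $u(t,0)=0$. Near this particle the kernel of $\U$ is the Stokeslet plus a kernel whose derivatives of order $k$ are $O(|x-y|^{-k})$. With the $W^{2,6}$ estimate for the Stokes system, this gives for $\rho\leq1$
\begin{equation}\label{K1}
\sup|\D v|+\rho^{\frac12}[\D v]_{C^{1/2}}\leq C\|v\|_\rho,\qquad \|v\|_\rho:=\rho^{-\frac12}\|v\|_{L^2}+\rho^{\frac12}\|v\|_{L^6}.
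\end{equation}
For compactly supported $v$ we also have $\|\D v\|_{C^{1/2}}\leq C\|\curl v\|_{L^\infty}$. Let $[M]_r$ be $r^{1/2}$ times the $C^{1/2}$ seminorm of $M$ on the shell $r/2\leq|x|\leq2r$. If $v$ is supported in the shell of radius $\rho$ and $|x|=r$, then
\begin{equation}\label{K2}
[\D v]_r+|\D v(x)-1_{r<\rho}\D v(0)|\leq C\min(r/\rho,\rho/r)^{\frac12}\rho^{\frac12}\|v\|_{L^6}.
\end{equation}
Finally, splitting the kernel at distance $\gamma^2$ shows that, for $v$ supported in a unit ball,
\begin{equation}\label{K3}
|v|\leq1\ \text{ and }\ \Bigl|\int v\cdot\Xi\Bigr|\leq\gamma^9\|\Xi\|_{C^{1/2}}\text{ for all }\Xi\quad\Longrightarrow\quad\|\D v\|_{C^{1/2}}\leq C\gamma .
\end{equation}

\subsection*{Hyperbolic flows.}
For a unit vector $n$ we put $H_n=\frac12(I-3n\otimes n)$, and $H=H_{e_3}=\diag(\frac12,\frac12,-1)$. We fix a small absolute $\eta_0$. The flow is \emph{hyperbolic} in a region if there are a rate $S(t,r)>0$ and a unit vector $n(t,r)$, where $r=|x|$, such that in this region
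\begin{gather*}
|\nabla u-SH_n|+r^{-1}|u-SH_nx|+[\nabla u]_r\leq\eta_0S,\\
|r\partial_r(\log S,n)|+S^{-1}|\partial_t(\log S,n)|\leq\eta_0 .
\end{gather*}
The \emph{age} along a trajectory is $\tau=|\int S\,dt|$. We set $a_+=\frac12$, $a_-=1$ and
\begin{equation*}
\CC^+=\{|x\cdot n|\leq|x|/10\},\qquad \CC^-=\{|x\wedge n|\leq|x|/10\}.
\end{equation*}

Each generation will have a starting time $t_j$, a largest length $\bar\rho_j$, and a function $\zeta$ defined at time $t_j$, with
\begin{equation}\label{zeta}
|\nabla\zeta-n|\leq\eta_0,\qquad |\nabla\zeta(x)-\nabla\zeta(x')|\leq(|x-x'|/\bar\rho_j)^{\frac12}\quad\text{if }\zeta(x)=\zeta(x').
\end{equation}
The \emph{past leaves} are the transported level surfaces of $\zeta$. The \emph{future leaves} are the material curves that are parallel to $e_3$ at time $T$, when $n$ will be close to $e_3$. The sign $+$ refers to the future and the sign $-$ to the past.

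\begin{lemma}\label{hyp}
The following holds for trajectories in a hyperbolic region, as $\pm t$ increases.
\begin{itemize}
\item[(a)] The cone $\CC^\pm$ is invariant, and in it $|x|$ grows like $e^{(a_\pm+O(\eta_0))\tau}$.
\item[(b)] If $\psi$ is transported and constant on the leaves of sign $\pm$, then $|\nabla\psi|$ decays like $e^{-(a_\pm+O(\eta_0))\tau}$.
\item[(c)] Let $x,x'\in\CC^\pm$ be joined within such a leaf by an arc of length $d\rho$, where $d$ is small and $\rho\leq\min(|x|,\bar\rho_j)$. Then $|\nabla\psi(x)-\nabla\psi(x')|\leq Cd^{\frac12}|\nabla\psi(x)|$.
\end{itemize}
\end{lemma}

\begin{proof}
Take the age as time and a frame that follows $n$. Positions and tangent vectors then solve $\dot y=(H+O(\eta_0))y$. Narrow cones around $n^\perp$ are invariant forward, and narrow cones around $n$ are invariant backward. This gives (a) and (b).

In (c) the arc contracts at least like $e^{-(1/2-C\eta_0)\tau}$. At the terminal time, $T$ or $t_j$, the two gradients are equal or are compared by \eqref{zeta}. We solve $\dot g=-\nabla u^Tg$ from that time back to the present. By (b), $\nabla\psi$ grows in this direction at the largest possible rate, up to $O(\eta_0)$. Duhamel's formula and the bound on $[\nabla u]_r$ therefore bound the relative difference by $Cd^{\frac12}(1+\int_0^\infty e^{-\tau/4+C\eta_0\tau}d\tau)$.
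\end{proof}

\subsection*{Pulses in a linear flow.}
A \emph{path} is a bounded trace free matrix function $A(t)$, $t\in\R$, whose linear flow is hyperbolic for $|t|\geq L_0$, with rate comparable to $1$ at $t=\pm L_0$. Here $L_0$ is absolute. Up to factors, there is one solution $n(t)$ of $\dot n=-A^Tn$ that decays at $-\infty$, and one solution $e(t)$ of $\dot e=Ae$ that decays at $+\infty$. We take them of size $1$ at $t=0$.

We shall use the roughness of exponential dichotomies \cite{Co} in the following form. A small perturbation $E(t)$ of the path moves the directions of $n(0)$ and $e(0)$ by at most $C\int e^{-\tau}|E|\,dt$. If $E$ is only controlled up to age $\tau_0$, and the cone conditions hold afterwards, one adds $Ce^{-\tau_0}$.

Let $z=n(0)\cdot x$, and let $y=(y_1,y_2)$ be linear coordinates that vanish on $e(0)$. If $n(0)\cdot e(0)\neq0$, then $(y,z)$ is a coordinate system. A \emph{profile} is a function $b\in C_c^\infty(\R^3)$ such that, for some $h>0$,
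\begin{equation*}
\partial_zb=0\ \text{ for }|z|\leq h,\qquad \nabla_yb=0\ \text{ for }|y|\leq h .
\end{equation*}
We transport a form $v$ by the linear flow from time $0$, convolve it with the Stokeslet, and denote by $G[v](t)$ the gradient of the result at the origin. For $v=\sin(\xi\cdot x)\,dz$ we find $G[v]=\Gamma(n(t),\xi(t))$, where $\dot\xi=-A^T\xi$ and
\begin{equation*}
\Gamma(n,\xi)=|\xi|^{-2}\Bigl(n-\frac{n\cdot\xi}{|\xi|^2}\,\xi\Bigr)\otimes\xi .
\end{equation*}
We write $\lt=1+|t|$.

\begin{lemma}\label{profile}
Let $c,\delta>0$. Consider the paths with $|n(0)\cdot e(0)|\geq c$, and the measures $m$ of mass at most $1/c$ carried by
$\{|\xi|\leq1/c,\ |\xi\wedge n(0)|\geq c,\ |\xi\cdot e(0)|\geq c\}$.
There is a profile $b$, depending continuously on these data, with uniform $h$, support and derivatives, such that
\begin{equation*}
\Bigl|G[\partial_zb\,dz](t)-\int\Gamma(n(t),\xi(t))\,dm\Bigr|\leq\delta\lt^{-4}.
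\end{equation*}
\end{lemma}

\begin{proof}
The functions $\Gamma$ decay exponentially in the age, uniformly. So we may mollify $m$. The superposition of the waves is then $\partial_zb$ with $b$ in the Schwartz class. Modulo an exact form, $\partial_zb\,dz$ equals $-\nabla_yb\cdot dy$. Applying \eqref{K1} to the first form for $t\leq0$ and to the second for $t\geq0$, we get
$|G|\leq C\lt^{-5}\|\nabla b\|_{L^2\cap L^6}$.
It remains to approximate $b$ in this norm. We cut it off at infinity and compose it with maps that collapse $\{|z|\leq h\}$ and $\{|y|\leq h\}$.
\end{proof}

\subsection*{Pulses in the actual flow.}
A pulse has a central time, a length $\rho\leq\bar\rho_j$ and a rate. We normalize them to $0$, $1$ and $1$. Given a path $A$ and a large $W$, we assume that $\rho\leq1/W$ and that
\begin{equation}\label{ass}
\begin{gathered}
\text{the flow is hyperbolic for }|x|\geq1,\ |t|\geq L_0,\\
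|\nabla u-A|+|u-Ax|\leq1/W\quad\text{for }1/W\leq|x|\leq W,\ |t|\leq W .
\end{gathered}
\end{equation}
The first line concerns the times between $t_j$ and $T$, and a fixed ball which none of the trajectories below will leave. We write $o(1)$ for quantities that tend to $0$ as $W\to\infty$.

At time $0$, let $z_-$ be the function that is constant on past leaves and equals $z$ on a fixed line through $0$ transverse to $\{z=0\}$. Let $y_+$ be constant on future leaves and equal to $y$ on a fixed plane through $0$ transverse to $e(0)$. Then
\begin{equation}\label{coord}
z_-=z+o(1)\ \text{ in }C^1_{loc}(\{z\neq0\}),\qquad y_+=y+o(1)\ \text{ in }C^1_{loc}(\{y\neq0\}).
\end{equation}
Indeed, the directions of the leaves converge by roughness. This proves \eqref{coord} on the reference line and plane. To compare a point with the reference point of its leaf, move both to the time $\pm t_1$, with $t_1$ large. They are then in $\CC^\pm$, at distance $O(e^{-t_1/3})$. We apply Lemma \ref{hyp}(c) and come back, which costs a factor $Ce^{C\eta_0t_1}$. Letting $W\to\infty$ and then $t_1\to\infty$ gives \eqref{coord}.

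The \emph{pulse} with profile $b$ is the form given at time $0$ by
\begin{equation*}
v^-=\partial_zb(y_+,z_-)\,dz_- .
\end{equation*}
It is well defined, because $b$ does not depend on a coordinate where \eqref{coord} fails for it. It differs by an exact form from $v^+=-\nabla_yb(y_+,z_-)\cdot dy_+$. A pulse of \emph{amplitude} $\mu$ is $\mu v^-$.

The pulse has two halves, on which $z_->0$ and $z_-<0$. If $b$ is supported in $|z|\leq R$, the \emph{slab} of a half is the union of the past leaves with $h/2\leq\pm z_-\leq2R$. Its \emph{tubes} $O_k$, $k=1,2,3$, are the material parts of the slab where $|y|\leq kh/4$ at time $0$. In $O_3$ the coefficient of $v^-$ depends only on $z_-$, so $v^-$ is closed there.

\begin{lemma}\label{pulse}
For $|x|=r$ we have
\begin{gather}
[\D v^-]_r+|\D v^-(t,x)-1_{r<1}\D v^-(t,0)|\leq C_b\min(r,1/r)^{\frac15}\lt^{-5},\label{P1}\\
|\nabla^k\D v^-(t,0)|\leq C_{b,k}\lt^{-5},\qquad \D v^-(t,0)=G[\partial_zb\,dz](t)+o(1)\lt^{-4}.\label{P2}
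\end{gather}
The last relation also holds after one derivative in $x$. The points of a slab outside $O_1$ are \emph{safe}: on $[t_j,T]$ they stay at distance at least $c_b$ from the origin, and $\int|\nabla u|\,dt\leq C\log(1/\rho)+C_b$ along their trajectories.
\end{lemma}

\begin{proof}
We use $v^-$ for $t\leq0$ and $v^+$ for $t\geq0$. Their supports avoid $\{z=0\}$ and $\{y=0\}$ respectively. So they stay away from the origin, and they enter $\CC^\mp$ while the flow is still almost linear. Suppose that they lie in $|x|\leq R$ at time $0$. By Lemma \ref{hyp},
\begin{equation*}
|x|\leq CRe^{(a_\pm+C\eta_0)\tau},\qquad |v^\pm|\leq Ce^{-(a_\pm-C\eta_0)\tau}|v^\pm(0)|,\qquad \lt\leq C(1+\tau)e^{C\eta_0\tau}.
\end{equation*}
Hence the part $v_k$ that lies in the shell of radius $2^k$ satisfies
\begin{equation}\label{shell}
2^{k/2}\|v_k(t)\|_{L^6}\leq CR^{\frac34}\,2^{-k/4}\lt^{-5}\|v^\pm(0)\|_{L^6}.
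\end{equation}
Summing \eqref{K2} over $k$ gives the bounds. The convergence in \eqref{P2} follows from \eqref{coord} for bounded $t$, and from the bounds for large $t$.

Let $x$ be a point of the slab and $p$ the reference point of its leaf. Up to a time $-t_1$ that depends only on $b$, the point $p$ lies in $\CC^-$ and approaches the origin. The chord $x-p$ stays in a narrow cone around $n^\perp$ as long as $|x-p|\leq20|p|$. As soon as this inequality fails, $x$ belongs to $\CC^+$, and it moves outward from then on. If the inequality still holds at time $-t_1$, then $x$ is in a bounded set where the flow is almost linear. Being outside $O_1$, it enters $\CC^+$ in a bounded time. In both cases Lemma \ref{hyp}(a) bounds the total age.
\end{proof}

\section{Acceleration of a strain}\label{accel}

\subsection*{The first strain.}
We begin with a piece that starts the process.

\begin{lemma}\label{base}
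Given $T$ and $\delta'>0$, there are $\delta''>0$ and a smooth form $v$ with the following property. If the velocity $u'$ of the other pieces satisfies $|\nabla u'|+|u'|/|x|\leq\delta''$ on the shells visited by $v$, then $|\D v(t,0)-H|\leq\delta'$ on $[0,T]$. The form $v$ vanishes near the origin, and its support and its $L^2$ norm can be taken arbitrarily small without changing $\delta''$.
\end{lemma}

\begin{proof}
For $F\in SL_3$, and with $k$ running over the unit circle of $e_3^\perp$, let
\begin{equation*}
\mathcal G(F)=-\frac1{2\pi}\int\!\!\int_\R\operatorname{sign}(s)\,\Gamma\bigl(F^{-T}e_3,F^{-T}(k+se_3)\bigr)\,ds\,dk .
\end{equation*}
The integrand and its derivative in $F$ are $O((1+s^2)^{-1})$, so $\mathcal G$ is locally Lipschitz. For $F=e^{tH}$ the integral in $s$ equals $e_3\otimes e_3-k\otimes k$. Thus $\mathcal G(e^{tH})=H$.

As in Lemma \ref{profile}, there is $a\in C_c^\infty(\R^3\setminus\{0\})$ such that the image of $a\,dx_3$ by $F$ has a gradient at the origin arbitrarily close to $\mathcal G(F)$, uniformly for $F$ in a given compact set. Let $v$ be the sum of $l_0$ copies of this form, with amplitude $1/l_0$ and lengths $2^{-l}\rho$.

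Let $A_l$ be the gradient at the origin of the first $l$ copies, and $F_l$ its fundamental matrix. As long as $|\nabla u|\leq C$ on their shells, each copy meets a bounded number of shells. By \eqref{K2}, the flow on copy $l$ is then $F_l$ up to $O(1/l_0+\delta'')$. So $A_{l+1}-A_l=l_0^{-1}(\mathcal G(F_l)+\text{error})$, with an arbitrarily small error. Gronwall's lemma in $l$ only involves the Lipschitz constant of $\mathcal G$. It gives $|A_l-(l/l_0)H|\leq\delta'$, and a continuity argument in time concludes. Finally, $\|v\|_{L^2}\leq C\rho^{1/2}$.
\end{proof}

\subsection*{A linear lemma.}
Let $n(t)$ be the unit vector in the direction of a solution of $\dot n=-A^Tn$. Given a rate $S$, we decompose
\begin{equation}\label{dec}
A=S\,(H_n+X\otimes n+n\otimes Y+Z),
\end{equation}
where $X,Y\perp n$, and $Z$ preserves $\R n$ and $n^\perp$. To a time $t_0$, a unit vector $k\perp n(t_0)$ and a sign $\sigma$, we associate the wave whose two covectors at time $t_0$ are $n(t_0)$ and $k+\sigma n(t_0)$.

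\begin{lemma}\label{linear}
Let $\delta>0$ and let $\eta$ be small depending on $\delta$. Suppose that $S=1$ and $|X|+|Y|+|Z|\leq4\eta$ on $\R$. There are amplitudes $c(t_0,k,\sigma)$, bounded by an absolute constant and continuous with respect to $A$, such that
\begin{equation*}
\sum_\sigma\frac1{2\pi}\int\!\!\int c\,\Gamma\,dk\,dt_0=H_n+X'\otimes n+O(\delta\eta),\qquad X'\perp n,\quad |X'|\leq\tfrac23\sup|X+Y| .
\end{equation*}
\end{lemma}

\begin{proof}
We use a frame, rotating at speed $O(\eta)$, in which $n=e_3$. This does not change $X+Y$. Write $\xi/|\xi|=\cos\psi\,k+\sin\psi\,e_3$, where $k$ now depends on time. Then
\begin{equation*}
\Gamma=\gamma\,(-\sin\psi\,k+\cos\psi\,e_3)\otimes(\cos\psi\,k+\sin\psi\,e_3),\qquad \gamma=|n\wedge\xi|/|\xi|^2,
\end{equation*}
with the unnormalized covector $n$ in the formula for $\gamma$.

If $A=H$, then $\tan\psi=\sigma e^{3(t-t_0)/2}$ and $\gamma=|\sin\psi|\cos\psi$. After summation over $\sigma$, the amplitudes $-\sigma$ and $1$ produce respectively
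\begin{equation*}
2\sin^2\psi\cos^2\psi\,(k\otimes k-e_3\otimes e_3),\qquad
2|\sin\psi|\cos\psi\,(\cos^2\psi\,e_3\otimes k-\sin^2\psi\,k\otimes e_3).
\end{equation*}
Since $\int\sin^2\psi\cos^2\psi\,dt=\frac13$, the amplitude $c_0=-\frac32\sigma$ produces exactly $H$. For the given $A$ it produces $H+g$, where $|g|+|\dot g|\leq C\eta$ and the horizontal block of $g$ is symmetric.

The Fourier transforms of $\sin^2\psi\cos^2\psi$ and $|\sin\psi|\cos^3\psi$ are Beta functions without real zeros. We approximate $g$ within $\delta\eta$ by convolution with a kernel of compact spectrum, and divide by these transforms. This gives a correction of $c_0$, of size $C_\delta\eta$, which cancels all the entries of $g$ except those of type $X$. Its effects for $A$ and for $H$ differ by $C_\delta\eta^2$. The sum is now $H+X'\otimes e_3+e_3\otimes Y'+Z'$, with $Y',Z'=O(\delta\eta)$.

To bound $X'$ we use an identity satisfied by each wave. With $\Gamma_{3k}=e_3\cdot\Gamma k$ and similar notation, we have $\gamma=\Gamma_{3k}-\Gamma_{k3}$. Differentiating $|n\wedge\xi|/|\xi|^2$ gives
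\begin{equation*}
\dot\gamma=(A_{kk}-A_{33})(\Gamma_{3k}+\Gamma_{k3})-(A_{k3}+A_{3k})(\Gamma_{kk}-\Gamma_{33}).
\end{equation*}
We multiply by $ck$ and sum over the waves. The terms that contain $\dot k$ or $A_{kk}-A_{33}-\frac32$ are $O(C_\delta\eta^2)$, because their leading parts are odd in $\sigma$. We obtain
\begin{equation*}
\frac d{dt}(X'-Y')=-\frac32(X'+Y')+X+Y+O(C_\delta\eta^2).
\end{equation*}
Since $X'-Y'$ is bounded on $\R$, it follows that $|X'|\leq\frac23\sup|X+Y|+C\delta\eta$. We move the last term into the error.
\end{proof}

\subsection*{The levels.}
Let $\ep$ be small and $D$ large. Level $i\geq0$ has rate $s_i=(1+\ep)^i$ and length $\rho_i$. A generation consists of consecutive levels with $\rho_{i+1}=\rho_i/2$, and there is a large gap of lengths between generations. The first level of generation $j$ has rate $\bar s_j$ and length $\bar\rho_j$, and $\bar s_{j+1}/\bar s_j\simeq Q_j^{C_1}$. We put
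\begin{equation*}
I_j=t_j+\bar s_j^{\,-1}[T_j+2D,\ T_j+2D+1],\qquad t_1=0,\quad T_1=D,\quad T_j=C_2\log Q_j\ \ (j\geq2),
\end{equation*}
and $T=7D$. The interval of length $(T_{j+1}+5D)/\bar s_{j+1}$ that starts at $t_{j+1}$ will be contained in $I_j$. The exponents $C_1$ and $C_2$ are absolute and will be chosen in Section \ref{amplif}.

Let $\chi$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For a level $i$ of generation $j$ we define
\begin{gather*}
\mu_i(t)=\ep s_i\,\chi\bigl(s_i\operatorname{dist}(t,I_j)/D\bigr),\qquad S_i=1+\sum_{l<i}\mu_l,\\
w_i(t)=\bigl(1+s_i\operatorname{dist}(t,\operatorname{supp}\mu_i)\bigr)^{-3}.
\end{gather*}
If $\mu_i(t)\neq0$, then $\mu_l(t)=\ep s_l$ whenever $s_l\leq s_i/2$, so $S_i(t)\geq s_i/2$. Consequently
\begin{equation}\label{sums}
|\dot S_i|\leq CS_i^2/D,\qquad s_iw_i+\sum_{l\leq i}\ep s_lw_l\leq CS_i .
\end{equation}
For the second bound, note that $1/S_i$ is Lipschitz. So a level $l\leq i$ with $s_l>8S_i(t)$ has $\operatorname{dist}(t,\operatorname{supp}\mu_l)\geq c/S_i(t)$. The same facts show that $w_i$ and $S_i$ change by a factor at most $Ce^{\tau/4}$ over an age $\tau=\int S_i\,dt$.

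Let $A_i(t)$ be the gradient at the origin of the first strain and of all the levels $l<i$. We extend it by $H$ outside $[0,T]$. We decompose it by \eqref{dec} with $S=S_i$, which defines $n_i,X_i,Y_i,Z_i$.

To define level $i$, we apply Lemma \ref{linear} to $A_i/S_i$, with the age as time, and multiply the amplitudes by $\mu_i(t_0)$. We group the times $t_0$ in intervals of length $1/s_i$. By Lemma \ref{profile}, with accuracy $\delta\eta$, each group gives a pulse of length $\rho_i$, rate $s_i$ and amplitude $O(\ep s_i)$.

The profiles depend on $\delta$ and $\eta$. We choose $W$, $D$ and $1/\ep$ afterwards. Summing \eqref{P1} with the help of \eqref{sums}, we see that the part $u^\circ$ of the velocity due to the first strain and to the levels satisfies
\begin{equation}\label{nearlin}
|\nabla u^\circ-A_i|+\rho_i^{-1}|u^\circ-A_ix|+[\nabla u^\circ]_{\rho_i}\leq C_b\,\ep S_i\qquad\text{for }|x|\simeq\rho_i,
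\end{equation}
provided that $\bar\rho_1$ is small. The same holds in the gaps. This estimate remains true if the pulses are multiplied by factors in $[0,1]$.

\begin{proposition}\label{speed}
Let $\delta$ be a small absolute constant, and take $\delta'\leq\delta\eta$ in Lemma \ref{base}. If all the pulses of the levels $l<i$ are present, then
\begin{equation}\label{good}
|X_i|\leq\eta,\qquad |Y_i|+|Z_i|\leq\eta/10 .
\end{equation}
This remains true if an error $O(\delta\eta\,\ep s_lw_l)$ is added to the gradient of level $l$.
\end{proposition}

\begin{proof}
We argue by induction. By Lemmas \ref{linear} and \ref{pulse} and the slow variation of $\mu_l$,
\begin{equation*}
A_{l+1}=A_l+\mu_l(H_{n_l}+X'_l\otimes n_l)+E_l,\qquad |X'_l|\leq\tfrac34\eta,\quad |E_l|\leq C\delta\eta\,\ep s_lw_l .
\end{equation*}
The middle term preserves $n_l^\perp$, so only $E_l$ moves $n_l$. By roughness, $|n_{l+1}-n_l|\leq C\delta\eta\,\ep s_lw_l/S_l$. Hence $S_l|X_l|$ increases by at most $\frac34\eta\mu_l+C\delta\eta\,\ep s_lw_l$, and $S_l(|Y_l|+|Z_l|)$ by at most $C\delta\eta\,\ep s_lw_l$. We sum over $l$ and use \eqref{sums}.
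\end{proof}

By \eqref{nearlin} and \eqref{good}, $u^\circ$ is hyperbolic for $|x|\geq\rho_i$, with $S$ and $n$ obtained by interpolating $S_l$ and $n_l$ in $\log r$. It also satisfies the second line of \eqref{ass} for the pulses of level $i$.

\section{Control of the flow near the origin}\label{control}

We work on the interval $I_j$, well inside the last level of generation $j$. The unit of time is $1/\bar s_{j+1}$, and the frame follows the vector $n_i$ left by that level. The gradient of the outer pieces is then $H+O(\eta)$. We add further pulses, which belong to generation $j$ and occupy a bounded range of lengths. Their role is to turn the fluid so that the strain undoes its own effect.

\subsection*{Turnings.}
Let $E=(e_3-e_1)\otimes(e_1+e_3)$ and $\Gamma_0(t)=\Gamma(e^{-tH}e_3,e^{-tH}(e_1+e_3))$. A direct computation shows that the path $A^\kappa=H+3\kappa\Gamma_0$ has the fundamental matrix
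\begin{equation*}
F_\kappa(t)=e^{tH}\Bigl(I+\frac{\kappa}{1+e^{-3t}}E\Bigr).
\end{equation*}
Its net effect is the matrix $M_\kappa=I+\kappa E$. For $\kappa=1$ this matrix sends $e_1,e_2,e_3$ to $e_3,\ e_2,\ 2e_3-e_1$.

In the coordinates $F_\kappa(0)^{-1}x$ we have $n=e_3$ and $e=(\kappa,0,1-\kappa)$. The wave $\xi=e_1+e_3$ produces $\Gamma_0$ for every $\kappa$, because $\xi(t)$ and $n\wedge\xi$ do not depend on $\kappa$. Moreover $\xi\cdot e=1$. The difficulty is that $n\cdot e=0$ when $\kappa=1$.

We first reach $\kappa=1-\ep_1$, where $\ep_1$ is small. We use $l_1$ pulses with the same central time, lengths in ratio $\frac12$, and amplitude $3\ep'$, where $\ep'=(1-\ep_1)/l_1$. Different turnings will be at least a time $L$ apart.

The path of pulse $l$ is the gradient at the origin of all the larger pieces for $|t|\leq L/2$, and is $A^{l\ep'}$ for other times. Its profile represents the single wave $\xi(0)=e_1+e_3$, with $n$ normalized by $|n(0)\wedge\xi(0)|=1$. If this path is within $d_l$ of $A^{l\ep'}$, the wave produces $\Gamma_0+O(d_le^{-|t|})$, with a constant independent of the profile. So $d_{l+1}\leq(1+C\ep')d_l$, up to the errors of Lemmas \ref{profile} and \ref{pulse}, multiplied by $\ep'$, and to the tails of the other turnings.

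Given $\delta_1\ll\ep_1$, we choose the profiles, then $\ep'$, then $L$, then $\eta$. By Gronwall's lemma the $l_1$ pulses have at the origin the gradient
\begin{equation*}
3(1-\ep_1)\Gamma_0+O(\delta_1\lt^{-4}).
\end{equation*}
The second line of \eqref{ass} follows as in \eqref{nearlin}. The first line fails near the other turnings, but only within a bounded distance of the origin. We remove these sets from \eqref{ass}. For $L$ large, no trajectory used in Section \ref{pulses} meets them.

\subsection*{The last pulse.}
After a large gap of lengths we place one more pulse, of amplitude $\ep_1$. We compare the flow with the path $A^1$, so that $o(1)$ now refers to $\ep_1\to0$. We write $F_1(0)^{-1}x=(s,y_1,y_2)$. Thus $e=\partial_s$ and $z=y_2$. Here $dz$ decays in both directions of time, so $|G[a\,dz]|\leq C\lt^{-5}\|a\|_{L^2\cap L^6}$ for every $a$.

Given $\delta_0$, we choose an odd function $a'\in C_c^\infty(\{z\neq0\})$ with
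$|G[a'dz]-3\Gamma_0|\leq\delta_0\lt^{-4}$.
We also choose an even function $a''\in C_c^\infty(\{z\neq0\})$ whose velocity $u''$ satisfies
\begin{equation}\label{quad}
\int_\R n(t)\cdot\nabla^2u''(t,0)\bigl(e(t),e(t)\bigr)\,dt\neq0 .
\end{equation}
This is possible because the integral equals $\int a''\,\partial_s^2\Theta$, where
\begin{equation*}
\Theta=\frac1{8\pi}\int_\R\Bigl(\frac{|n|^2}{|x|}+\frac{(n\cdot x)^2}{|x|^3}\Bigr)dt
\end{equation*}
is computed along the linear trajectory. For $z\neq0$ this function is positive and tends to $0$ as $|s|\to\infty$, so it is not affine in $s$. By parity, $a'$ gives no second derivative of the velocity at the origin, and $a''$ gives no first derivative.

Let $a=(1-p)a'+qa''$, with parameters $|p|\leq1$ and $|q|\leq q_0$. We regard $a$ as a function of $(s,y_+)$, and put $c=\partial_sz_-$, the derivative being taken along the future leaves. Let $\chi_1\geq0$ be a bump function on $[1,2]$, and let $\Lambda$ be large, chosen before $\ep_1$. The last pulse is $\ep_1v^-$, where
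\begin{equation*}
v^-=\Bigl(a-\chi_1(s/\Lambda)\frac{\int a\,c\,ds}{\int\chi_1(s/\Lambda)\,c\,ds}\Bigr)dz_- .
\end{equation*}
We define it when, on the future leaves that meet the support of $a$,
\begin{equation}\label{cc}
|c|\leq C\ep_1\ \text{ near }\operatorname{supp}a,\qquad \ep_1/4\leq c\leq4\ep_1\ \text{ for }\Lambda\leq s\leq2\Lambda,
\end{equation}
with $C$ independent of $\Lambda$. The second term in $v^-$ is then $O(1/\Lambda)$.

The primitive $b$ of $v^-$ along the future leaves has compact support, and $v^+=v^--db$ vanishes on these leaves. Moreover $db=o(1)$. To see this, write $c=\partial_s(z_--y_{+,2})$, integrate by parts in $s$, and use \eqref{coord}. The gradient of the quotient is $o(1/\ep_1)$, and in $b$ it is multiplied by $\int^s\chi_1c\,ds=O(\Lambda\ep_1)$.

The proof of \eqref{P1} and \eqref{P2} now applies. In \eqref{shell} the second term of $v^-$ contributes $\Lambda^{3/4}\Lambda^{-1}\Lambda^{1/6}=\Lambda^{-1/12}$. So the constants do not depend on $\Lambda$, and this term is as small as we wish.

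Let us check that \eqref{cc} holds with room to spare, whether or not the last pulse is present. For the path $A^{1-\ep_1}$ we would have $c=\ep_1(1+o(1))$. Along the trajectories concerned, and for as long as we wish,
\begin{equation}\label{lastdev}
|\nabla u-A^{1-\ep_1}|\leq C\delta_1+C\ep_1\min(1,|x|^{-\frac15}).
\end{equation}
The trajectories with $s\geq\Lambda$ stay at distance at least $\Lambda^{1/3}/C$ from the origin. Roughness gives both claims.

We also need the safety statement of Lemma \ref{pulse} for the pulses of a turning. For the last pulse, we define the slice of $O_k$ in the leaf $z_-=z$ as the disc of center $(s,y_1)=(z/\ep_1,0)$ and radius $k|z|/(8\ep_1)$. The pulse vanishes there.

The proof of Lemma \ref{pulse} is unchanged before the turning. We must check that a point of the slab outside $O_1$ enters $\CC^+$ afterwards. Consider first the points at a bounded distance.
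\begin{itemize}
\item For the first $l_1$ pulses, the flow there is almost linear, and we conclude as before.
\item For the last pulse, the same argument applies within a distance independent of $\ep_1$. Beyond it, the right side of \eqref{lastdev} is a small multiple of $\ep_1$, while the point makes an angle at least $\ep_1/C$ with $e$. Roughness applies.
\end{itemize}
A point at a very large distance has spent a long age in $\CC^+$ before the turning. Its angle with $e_3^\perp$ is then much smaller than $\ep_1$. At its scale the flow is close to some $A^\kappa$ with $\kappa\leq1-\ep_1$, so its angle with $e$ is again at least $\ep_1/C$.

\subsection*{Cycles.}
A \emph{cycle} lasts a time $3L$ and contains turnings at the times $L$ and $2L$. Their parameters are $(p_1,0)$ and $(p_3,q)$. The second turning is rotated around $e_3$ by the angle $\frac\pi2+\ep_1p_2$. We call \emph{outer flow} the flow of the velocity due to the first strain and to the generations up to $j$. It is smooth near the origin, with absolute bounds in the units of the last pulse. Let $\Pi$ be its differential at the origin over one cycle.

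If $\int|A-H|\,dt$ is small on an interval of length $L$, the propagator is $B'e^{LH}B$, where $|B-I|+|B'-I|\leq C\int|A-H|\,dt$. Indeed, roughness removes the off-diagonal blocks, and the diagonal blocks commute with $H$. The formula for $F_\kappa$ reduces each model turning, by a bounded change of unknown, to a jump $M_\kappa$. So, if $\eta L\ll\delta_0\ep_1$,
\begin{equation*}
\Pi=B'e^{LH}M''e^{LH}M'e^{LH}B,
\end{equation*}
where $B,B',M',M''$ are within $C\delta_0\ep_1$ of their model values.

Let $\pi$ be the projection on $e_3^\perp$ and $\lambda_0=e^{3L/2}$. Then $e^{LH}=\lambda_0^{1/3}(\pi+\lambda_0^{-1}(I-\pi))$. Expanding the product, we find for $L$ large
\begin{equation*}
\Pi=\lambda_0B'VB+\Pi_0+O(\ep_1),\qquad V=(\pi M''\pi)(\pi M'\pi)=\ep_1\begin{pmatrix}p_1&p_2\\0&p_3\end{pmatrix}+O(\delta_0\ep_1).
\end{equation*}
Here $\Pi_0$ sends $e_1,e_2,e_3$ to $-e_2,\ e_3,\ -e_1$, and $\Pi_0^3=I$. For a bounded target $m\in\R^3$, the quantity
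\begin{equation}\label{tune}
\mathcal E=(\Pi_{11}-m_1,\ \Pi_{12}-m_2,\ \Pi_{22}-m_3)/(\lambda_0\ep_1)\qquad\text{satisfies}\qquad|\mathcal E-p|\leq\tfrac12,
\end{equation}
where $p=(p_1,p_2,p_3)$.

We shall use such inequalities as follows. If $|\mathcal E-p|\leq\frac12$, and if $p$ equals the projection of $p-\mathcal E$ on the closed unit ball, then $\mathcal E=0$. We call this fixed point equation for $p$ a \emph{tuning equation}. It will be solved in Section \ref{final}.

\begin{lemma}\label{cycle}
If $\mathcal E=0$, then in the unit of length $e^{-5L/2}/\ep_1$ the $2$-jet of the cycle is as close as we wish to that of $\Sigma_q\circ\Pi_0U_m$, where
\begin{equation*}
U_m=I-m_1e_3\otimes e_1-m_2e_3\otimes e_2-m_3e_1\otimes e_2,\qquad \Sigma_q(x)=x+qx_3^2w,
\end{equation*}
and $w\neq0$ is a fixed horizontal vector.
\end{lemma}

\begin{proof}
The two factors of $V$ are $\diag(1,0)+O(\ep_1)$ and $\diag(0,1)+O(\ep_1)$. Multiplying $V$ by the adjugate of the first factor, we see that $|V_{21}|$ is at most $C\ep_1$ times the largest of the other entries. So $\mathcal E=0$ implies that $\lambda_0V$ is bounded and that $\Pi=\Pi_0U_m+O(\ep_1)$.

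Let $F(t)$ be the differential at the origin of the outer flow from the beginning of the cycle. The quadratic term of the cycle is
\begin{equation*}
\tfrac12\,\Pi\int_0^{3L}F^{-1}\nabla^2u(t,0)(Fx,Fx)\,dt .
\end{equation*}
Since $\Pi^{\pm1}$ are bounded, we can estimate $F$ from either end of the cycle:
\begin{equation*}
|F|\leq C\min(e^{t/2},e^{3L-t}),\qquad |F^{-1}|\leq Ce^{(3L-t)/2}.
\end{equation*}
Thus $|F|^2|F^{-1}|\leq Ce^{5L/2}e^{-|t-2L|/2}$, and only the second turning matters. Because of the gaps, only its last pulse contributes to $\nabla^2u$ at the order $\ep_1$. Near $t=2L$ we have, up to small errors and with $F_1$, $e$ those of that turning,
\begin{equation*}
e^{-L}Fx=(\Pi x)_3\,e(t),\qquad e^{-L/2}\,\Pi F^{-1}=\pi M''F_1^{-1}.
\end{equation*}
In the model, the kernel of the last matrix is $\R e(t)$. Since $n\cdot e=0$, relation \eqref{quad} shows that $w\neq0$.
\end{proof}

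\begin{proposition}\label{gate}
For every $r$ there are a number of cycles, a unit of length, and a neighborhood of the identity in the group of volume preserving $r$-jets at the origin, with the following property. For each jet in this neighborhood there are tuning equations which imply that the outer flow over these cycles has exactly this jet. The pulses and their constants do not depend on $r$.
\end{proposition}

\begin{proof}
We use Chow's theorem in this form. If some one-parameter subgroups generate the Lie algebra of a Lie group, then a fixed finite product of them has a continuous right inverse near the identity. One takes a product that is a submersion at some point, and appends the inverse of its value there.

Three cycles, two of them with $m=q=0$, give the conjugates of $U_m$ and $\Sigma_q$ by the powers of $\Pi_0$. These contain the six elementary subgroups of $SL_3$ and a quadratic shear. The homogeneous divergence free fields of a given degree form an irreducible $SL_3$-module. So these subgroups generate the $2$-jets.

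We fix the corresponding product of cycles, and call it a block. This determines $q_0$, the bound on $m$, and the accuracy required in Lemma \ref{cycle}. In a chart at the identity, the block programmed for a jet $g$ in a small ball produces $g$ up to a quarter of the radius. One more tuning equation, with unknown $g$, gives exactly any $2$-jet close to the identity. The higher derivatives of a block have absolute bounds.

Now divide the unit of length by a large integer $\nu_r$. Let $X$ be a small linear or quadratic divergence free field. We can give each of $\nu_r$ consecutive blocks the $2$-jet of $\exp(X/\nu_r)$. Their terms of degree at least $3$ are $O(\nu_r^{-2})$. So their product has the $r$-jet of $\exp X$ up to $O(1/\nu_r)$. By irreducibility, the linear and quadratic fields generate the $r$-jets. A second use of Chow's theorem, with a third tuning equation, concludes.
\end{proof}

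\section{Amplification of small data}\label{amplif}

We fix a generation $j$ and write $Q=Q_j$, $P=Q_{j+1}=Q^k$ and $\bar\rho=\bar\rho_{j+1}$. The integer $k=k_j$ is so large that every absolute power of $Q$ met below is less than $P$. In turn, $Q$ is larger than all the constants that depend only on $k$.

\subsection*{Prescribed deformations.}

\begin{lemma}\label{step}
There are an absolute $C_0$ and a unit of length $\ell$, at least $Q^{-C_0}$ times that of the last pulse, with the following property. Let $g$ be the time one map of a compactly supported divergence free field, taken in a bounded subset of $C_c^\infty$ that depends only on $k$. We allow $g$ to be conjugated by a dilation of ratio between $1$ and $Q$.

Then at most $Q^{C_0}$ tuned cycles realize $g$, up to the translation that keeps the marked particle at the origin. The error is at most $Q^{-4k^2}$ in $C^3$ on a ball of radius $CQ$. The intermediate maps and their inverses are bounded by $Q^{C_0}$ in $C^3$.
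\end{lemma}

\begin{proof}
We extend the field periodically and truncate its Fourier series at the frequency $Q$. Then we use a splitting scheme of high order \cite{Yo} with $Q$ time steps. Both errors are smaller than any given power of $1/Q$. This reduces $g$ to a product of at most $Q^5$ shears $x\mapsto x+e\sin(\xi\cdot x+\phi)$, with $e\perp\xi$.

The rotation of $\xi^\perp$ by the angle $\pm\xi\cdot x$ is the flow of a quadratic divergence free field. Conjugating a translation by it gives a circularly polarized shear, and two such shears give a linearly polarized one. So $g$ is approximated by a composition of flows of divergence free fields of degree at most $2$. Their coefficients, their total time and the intermediate maps are bounded by $Q^C$. We recenter these fields at the marked particle.

Take $\ell$ equal to $Q^{-C'}$ times the unit of Proposition \ref{gate}, with $C'$ absolute and large. Cut the flows into time intervals of length $Q^{-2C'}$. The $r$-jet of each of the resulting maps lies in the neighborhood of Proposition \ref{gate}. In the unit $\ell$, the remainder of order $r+1$ is at most $C_rQ^{C-r}$. The accumulation of the errors costs an absolute power of $Q$. We choose $r$ depending on $k$.
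\end{proof}

We call such a sequence of cycles a \emph{step}. By variation of constants, adding a field with a small gradient changes a step in $C^1$ by at most $P$ times that gradient. The same holds in $C^{1,1/2}$.

\subsection*{A solenoid with two lobes.}
On a solid torus of revolution we use coordinates $(w,\theta)$, with $|w|\leq10$ and $\theta\in\R/2\pi\mathbb Z$. The coordinate $w_1$ is parallel to the axis, and the volume is a constant multiple of $dw\,d\theta$. Let $\mathbb T_A$ and $\mathbb T_B$ be the tubes of radius $1$ around $w=(-3,0)$ and $w=(3,0)$.

\begin{lemma}\label{solenoid}
There is an absolute $\lambda>1$ with the following property. Let $K$ be large and odd, and let $\vt=(\lambda^3K)^{-1/2}$. There are a handlebody $\HH$, equal to $\mathbb T_A\cup\mathbb T_B$ for $|\theta|\geq1/K$, and embeddings $g:\HH\to\operatorname{int}\HH$ and $g_*:\mathbb T_A\to\operatorname{int}\HH$, locally of the form
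\begin{equation*}
(w,\theta)\mapsto(\vt w+c(\theta),K\theta),
\end{equation*}
such that:
\begin{itemize}
\item[(a)] followed by the dilation of ratio $\lambda$, both extend to time one maps of compactly supported divergence free fields;
\item[(b)] $\HH$ is the union of two sides, containing $\mathbb T_A$ and $\mathbb T_B$, and $g$ maps each side into itself;
\item[(c)] $g_*$ maps $\{0<\theta<2\pi/K\}$ into the side $B$ and the rest into the side $A$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\lambda$ is large, $K$ discs of radius $\vt$ fit on a loose grid in a part of a unit disc, and can be braided there by translations. In $\mathbb T_A$ we put one disc at the center and the others in $w_1<-3-\frac14$. We let $g(\mathbb T_A)$ follow the closed braid $\sigma_1^{\pm1}\cdots\sigma_{K-1}^{\pm1}$, with exponent sum zero and no motion for $|\theta|\leq2$. The section $\theta=0$ is sent to the central disc. We do the symmetric construction in $\mathbb T_B$.

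Let $\gamma(\theta)$ go from $(-3,0)$ to $(3,0)$ along the upper half circle while $|\theta|\leq1/K$, with $\gamma(0)=(0,3)$, and let it be constant elsewhere. We obtain $\HH$ by adding the two tubes of radius $1$ around $w=\pm\gamma(\theta)$, $|\theta|\leq1/K$. On them we set
\begin{equation*}
g(w,\theta)=\bigl(\vt w\pm(1-\vt)\gamma(K\theta),\ K\theta\bigr).
\end{equation*}
This agrees with the previous definition on the overlaps, and $g$ is injective. Cutting the two new tubes at $\theta=0$ gives the two sides. For $g_*$ we take a closed braid of the same type, with $K-1$ strands in $\mathbb T_A$ and one in $\mathbb T_B$. Its last crossing is made by the two new tubes.

The non-central strands can be removed one at a time by Markov moves, across flat discs perpendicular to the axis that meet nothing else. The exponent sums vanish, so the framings are unchanged. Hence both embeddings are isotopic to the inclusion. After the dilation they preserve volume. Isotopy extension and Moser's theorem \cite{Mo}, applied in the connected complement and then to the isotopy, give (a).
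\end{proof}

We take $K\geq\lambda^{2k^2+30}$, depending only on $k$, and choose $m$ so that $N=N_j=K^m$ lies between $P^k$ and $KP^k$. Then $\lambda^m\leq Q$ and $\vt^{-2m}\leq PN$. In the rest of this section the constants may depend on $K$.

We shall choose successively
\begin{equation*}
Y,\quad X,\quad 1/\sigma,\quad M=K^{m_0},\quad 1/\kappa,\quad 1/\beta,\quad 1/\beta' .
\end{equation*}
Each is comparable to an absolute power of $P$, and exceeds a large power of those before it. We write $B_1$ for any bound that is a power of $1/\sigma$, and $B$ for any bound that is a power of $1/\kappa$. We set $\bar\rho=\ell/X$. Since $k$ is large, $N$ exceeds any given power of $1/\beta'$.

\subsection*{The program.}
Let $g_i=g$ for $1\leq i\leq m$, except that $g_{m_0+1}=g_*$. Let $E_i=g_i\circ\dots\circ g_1$ on $\mathbb T_A$. We shift $w$ so that $\mathbb T_A$ is centered at $w=0$. The marked particle is $(0,0)$, and $\nabla\theta$ is parallel to $e_3$ there. Lemma \ref{solenoid} divides the circle into $A$-intervals and $B$-intervals, with period $2\pi/M$, according to the side reached by $E_m$.

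Let $c(\theta)$ describe a small fixed simple loop of the $w$-plane, with $c=0$ for $|\theta|\leq1$. Let $\mathcal T$ translate $w$ by $-\vt^mc(\theta)$ on the side $A$, and by $-\kappa\vt^mc(\theta)$ on the side $B$. The \emph{program} consists of the $2m+1$ steps
\begin{equation*}
g_1,\ \dots,\ g_m,\quad \mathcal T,\quad g_m^{-1},\ \dots,\ g_1^{-1}.
\end{equation*}
The configuration $E_i(\mathbb T_A)$, in either half of the program, is called stage $i$. It is measured in the unit $\lambda^i\ell$. The inverse of the ideal total map is
\begin{equation*}
\Psi(w,\theta)=(w+c_\theta(N\theta),\theta),
\end{equation*}
where $c_\theta=c$ on the $A$-intervals and $c_\theta=\kappa c$ on the $B$-intervals. So $O(\log N)$ steps wind every line $w=\text{const}$ into $N$ loops.

The program starts at the beginning of $I_j$, and its final time is by definition $t_{j+1}$. It uses at most $Q^{C_0+1}$ cycles. We choose $C_1$ so that the program and generation $j+1$ fit in $I_j$.

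We shall assume that the steps of the actual flow have $C^1$ errors at most
\begin{equation}\label{err}
e_i=\begin{cases}\beta\vt^m&\text{for }g_i\text{ and }\mathcal T,\\ \beta\vt^m+P^{-10}K^{-3i/4}&\text{for }g_i^{-1},\end{cases}
\end{equation}
and $C^{1,1/2}$ errors at most $X^{1/2}e_i$. We include in this assumption the bounds $P$ in $C^1$ and $PX$ in $C^{1,1/2}$ for the intermediate maps and their inverses. We also assume that
\begin{equation}\label{before}
\begin{gathered}
\text{the flow from time $0$ to the start of the program, and its inverse,}\\
\text{are bounded by $P^C$ in $C^{1,1/2}$ on the particles of $\mathbb T_A$.}
\end{gathered}
\end{equation}

In either half, let $\tilde g_i$ be the actual map from stage $i-1$ to stage $i$. We put
\begin{equation*}
\chi_i=E_{i-1}^{-1}\circ\tilde g_i^{-1}\circ E_i,\qquad \Phi=\chi_1\circ\dots\circ\chi_m .
\end{equation*}
The \emph{labels} of a particle are $E_m^{-1}$ of its position at stage $m$. Thus $\Phi$ sends the labels to the position at stage $0$.

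\begin{lemma}\label{labels}
For $|w|\leq\frac12$ we have
\begin{equation*}
|\Phi-\mathrm{id}|\leq C\sum e_i\vt^{-i},\qquad |\partial_w(\Phi-\mathrm{id})|\leq C\sum e_i,\qquad |\partial_\theta\Phi|\leq C\beta N .
\end{equation*}
For small $\gamma\geq\beta^{1/2}$, the maps $\Phi^{\pm1}$ are within $\gamma$ of maps with Lipschitz constant $\gamma^{-C}$.

Regard the labels as functions of the position at stage $i$. Their slices $\theta=\text{const}$ have diameter $O(\vt^i)$. Moreover $|\nabla\theta|\leq CK^{-i}$ and
\begin{equation*}
\nabla w=\vt^{-i}\bigl(J_i(\theta)+O(\vt^i)\bigr)+O(\beta NK^{-i}),
\end{equation*}
with $J_i$ bounded. At the end of the program, a multiple $\zeta$ of the label $\theta$ satisfies \eqref{zeta} in a fixed small ball around the marked particle.
\end{lemma}

\begin{proof}
Let $\Delta=\diag(\vt,\vt,K)$. The matrix $DE_i\,\Delta^{-i}$ is unipotent, bounded, and Lipschitz as a function of $K^i\theta$. Hence
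\begin{equation*}
\chi_i-\mathrm{id}=\Delta^{-i}O(e_i),\qquad D\chi_i=\Delta^{-i}(I+O(e_i))\Delta^i .
\end{equation*}
In a product of the matrices $\Delta^{-1}(I+O(e_l))$, the $w$-directions are the most expanded, so they are preserved up to $O(\sum e_l)$. The same holds for the covector $d\theta$ in the inverse product. The remaining entries are bounded by $C+C\sum e_l(K/\vt)^l\leq C\beta N$. Since $\sum_{l>i}e_l\leq\vt^i$, this proves the bounds on the derivatives.

The maps $\Phi^{\pm1}$ are within $C(K^{-i/5}P^{-10}+\beta)$ of $(\chi_1\circ\dots\circ\chi_i)^{\pm1}$, whose Lipschitz constants are at most $K^{2i}$. This proves the approximation.

Finally, two points of a slice get closer as $i$ increases. We compare their covectors $d\theta$ as in Lemma \ref{hyp}(c). At distance $d\bar\rho$, the relative difference is at most $C(d/X+d^{1/2}\sum e_i)$. This gives \eqref{zeta}.
\end{proof}

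\subsection*{Creation of a pulse.}
At time $t_{j+1}$, a half of a pulse of generation $j+1$ has the form $f\,dZ(\zeta)$. The function $f$ is supported in the slab, and depends only on $\zeta$ in $O_3$.

The number of these pulses, their rates and the quantities $1/w_i$ are bounded by $P^C$, where $C$ depends only on $C_1$. We fix $A$ much larger than this $C$. The age of a pulse at time $t_{j+1}$ is at least $T_{j+1}$. By Lemma \ref{hyp} we can therefore choose $C_2$ so that
\begin{equation}\label{stored}
\|f\,dZ\|_{\bar\rho}\leq P^{-2A}.
\end{equation}
Outside the radius $\bar\rho$ the rate is $\bar s_{j+1}$, and the generation lasts $O(\log P)$ in the corresponding unit. So there is an absolute power $Y$ of $P$, independent of $X$, that bounds in the unit $\bar\rho$:
\begin{itemize}
\item the radius of the support of $f$ and of the tubes;
\item the Lipschitz norms of $f$ and $Z$;
\item the bi-Lipschitz constant of the parametrization of the tubes by round cylinders.
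\end{itemize}

\begin{proposition}\label{print}
Assume \eqref{err}, \eqref{before} and the hypotheses under which the pulse is defined. There is a smooth piece $v$, depending continuously on the flow, such that:
\begin{itemize}
\item[(a)] $\|v(0)\|_{C^l}\leq C_lP^{C(l+1)}/N$ for all $l$, and $\|\D v\|_{C^{1/2}}\leq P^C/N$ before the program, with absolute $C$ and $C_l$;
\item[(b)] during each step, $\sup|\D v|+\bar\rho^{1/2}[\D v]_{C^{1/2}}\leq P^{-A}e_i$;
\item[(c)] after $t_{j+1}$, the difference between $v$ and the half pulse has a gradient at most $P^{-A}$ in $C^{1/2}$, and its curl is carried by safe points.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{The seed.} In this paragraph $\Phi$ is the map of the second half of the program. By Lemma \ref{labels}, a mollification $\tilde f$ of $f\circ\Phi$ is within $\sigma$ of it and has its first few derivatives bounded by $B_1$. Near the labels of $O_2$ it equals a function $f_*(\theta)$. These labels are close to $w=0$.

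The small loops will create $\tilde f$ away from the tube. The large loops will create the circulation along the tube without putting any curl inside it.

Fix a form $\om_A(w)\cdot dw$ with small support and $\int\om_A\,dw=0$. We take it zero near $w=0$, closed near the loop $c$, and with circulation $2\pi$ along $c$. Let $F(w)$ be $1/2\pi$ times its circulation along $w+c$. Then $F=1$ near $0$. By Stokes' formula, the moments of $F$ of orders $0$ and $1$ vanish.

Let $f_\infty(w,\theta)$ be the combination of three fixed bumps, supported away from $w=0$, that has the same moments of orders $0$ and $1$ in $w$ as $\tilde f$. The slices of $\operatorname{supp}\tilde f$ have area $O(Y^2/X^2)$, so $|f_\infty|\leq Y^CX^{-2}$. The function
\begin{equation*}
f_B=\tilde f-f_*F-f_\infty
\end{equation*}
has vanishing moments and is zero near $O_2$.

Hence $f_B$ is the curl in $w$ of a compactly supported form with zero mean in $w$. This form is closed on the slices of a neighborhood of $O_2$, which are discs. Subtracting the $w$-gradient of a truncated potential, we make it vanish there. Let $\om_B$ be this form multiplied by $2\pi$ and divided by the area enclosed by $c$. Its first few derivatives are bounded by $B_1$.

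We regard $Z$ as a function of $\theta$. Choose a smooth $Z_B$ with the same increments as $Z$ on each period $2\pi/M$, and with $Z_B'$ supported well inside the $B$-intervals. Choose a smooth $h_A(\theta)$, constant near each $A$-interval, such that $Z_A'=h_A1_A$ has the same integral as $f_*Z'$ on each period. The seed is $N^{-1}\om\cdot dw$, where
\begin{equation*}
\om=h_A(\theta)\,\om_A(w)+\kappa^{-2}Z_B'(\theta)\,\om_B(w,\theta).
\end{equation*}
We have $\|\om\|_{C^2}\leq B$ and $\int\om\,dw=0$. The seed is closed within a distance $1/B$ of the image by $\Psi$ of the labels of $O_2$.

We pull the seed back from the start of the program to time $0$, and mollify it at a scale $P^{-C}$. This defines $v(0)$. By \eqref{before}, (a) holds, and at the start of the program $v$ equals the seed up to $\beta'/N$ in $L^\infty$. It is still closed on a slightly smaller set.

\smallskip
\emph{The effect of the program.} The map $\Phi$ of the first half, including the error of the step $\mathcal T$, is within $C\beta$ of the identity. Its $w$-derivative is within $Cm\beta\vt^m$ of that of the identity. So, after the step $\mathcal T$, the form $v$ is closed in $O_2$ and is given in the labels by
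\begin{equation*}
v=\bigl(\om(w+c_\theta(N\theta),\theta)\cdot c_\theta'(N\theta)+O(B\beta)\bigr)d\theta+N^{-1}\om'\cdot dw,
\end{equation*}
where
\begin{equation}\label{lateral}
|\om'|\leq B,\qquad\Bigl|\int\om'\,dw\Bigr|\leq B\beta' .
\end{equation}
The mean of the first coefficient over the fast variable $N\theta$ is a circulation. It equals $FZ_A'+f_BZ_B'+O(\kappa B_1)$.

Let $\Xi(w,\theta,N\theta)$ be the primitive of the oscillating part in the fast variable, vanishing at the multiples of $2\pi$. It is Lipschitz, since each $A$-interval and $B$-interval consists of whole turns. Subtracting $d\Xi/N$ removes the oscillating part and preserves \eqref{lateral}.

The primitives $\Delta_A$ of $Z_A'-f_*Z'$ and $\Delta_B$ of $Z_B'-Z'$ are $O(B_1/M)$. By Lemma \ref{labels}, we can replace $F$ and $f_B$, up to $\sigma$, by functions $F^\sharp$ and $f_B^\sharp$ of the final position with Lipschitz norm $B_1$. Modulo an exact form we arrive at
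\begin{equation}\label{output}
v=f\,dZ-f_\infty\,dZ+\bigl(F^\sharp d\Delta_A+f_B^\sharp\,d\Delta_B\bigr)+O(\sigma X^C)\,d\theta+N^{-1}\om'\cdot dw .
\end{equation}

\smallskip
\emph{Proof of (b).} Consider stage $i$ of the second half. By \eqref{stored}, the choice of $X$ and $\sigma$, and Lemma \ref{labels}, the first, second and fourth terms of \eqref{output} have norm $\|\cdot\|_{\bar\rho}$ at most $CP^{-2A}K^{-i}$.

The third term is bounded by $B_1K^{-i}$. Modulo an exact form, it is also bounded by $B_1M^{-1}\vt^{-i}$. The geometric mean of these two bounds, with weights $\frac9{10}$ and $\frac1{10}$, is at most $B_1M^{-1/10}K^{-3i/4}$.

The last term equals $O(B\beta K^{-i})$ plus
\begin{equation}\label{cancel}
N^{-1}\vt^{-i}\bigl(\om''+O(B\beta'+B\vt^i)\bigr),
\end{equation}
where $|\om''|\leq B$, and $\om''$ has zero mean on slices of diameter $O(\vt^i)$. By \eqref{K3}, the gradient of \eqref{cancel} is at most
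\begin{equation*}
BN^{-1}\vt^{-i}\bigl(\vt^{i/18}+\beta'\bigr)\leq B\vt^m\bigl(\vt^{m/18}+\beta'\bigr)\leq P^{-2A}\beta\vt^m .
\end{equation*}

At stage $i$ of the first half, we apply Lemma \ref{labels} to $\chi_1\circ\dots\circ\chi_i$, whose $\theta$-derivative is now $O(K^i)$. It shows that the whole form $v$ is of type \eqref{cancel}.

Within a step, the $L^p$ bounds change by a factor at most $P$, and the bound used in \eqref{K3} by a power of $X$. This proves (b).

\smallskip
\emph{Proof of (c).} The form $f_\infty\,dZ$ has size at most $Y^C/X$ in the original units. It lies in $\CC^+$, at a distance comparable to $\ell$. Its later deformation is at most $\ell^{-C}\leq P$, so it is negligible.

The last three terms of \eqref{output} give, modulo an exact form, a form $R$ of size $\sigma X^C$. It is supported in the slab and closed in $O_2$. In $O_2$ we write
\begin{equation*}
R=d\phi+\gamma\,dZ_0(\zeta),
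\end{equation*}
where $\phi$ vanishes at both ends of the tube, $Z_0$ goes from $0$ to $1$ across the slab, and $\gamma$ is a constant. Let $\chi$ be a cutoff equal to $1$ in $O_1$ and supported in $O_2$.

The form $R-d(\chi\phi)-\gamma\chi\,dZ_0$ and the curl of $\gamma\chi\,dZ_0$ are both $O(\sigma X^C)$. They are carried by safe points, whose deformation is at most $X^C$. We apply \eqref{K1} to the first and the estimate in terms of the curl to the second. Since $\sigma$ is chosen after $X$, (c) follows.
\end{proof}

For the first generation we take $\zeta=x_3$ and simply mollify $f$ and $Z$ at time $0$. Modulo an exact form, the error is small in $L^\infty$ and closed in $O_2$. So the proof of (c) applies to it.

\section{Blow-up of solutions}\label{final}

We now prove Theorem \ref{main}.

\subsection*{Choice of the constants.}
The absolute constants are fixed in the following order:
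\begin{itemize}
\item $\eta_0$ and $L_0$; then $a''$, $q_0$, $\delta_0$, $a'$, $\Lambda$ and $\ep_1$;
\item $\delta_1$, the other profiles of a turning, $\ep'$, the gap before the last pulse, and $L$;
\item $\delta$, $\eta$, the profiles of the levels, $W$, $D$, $\ep$, and the gap before the turnings;
\item the first strain and $\bar\rho_1$;
\item $C_0$, $C_1$, $A$, $C_2$ and the exponents of $Y,\dots,1/\beta'$.
\end{itemize}

Choose $\gamma>0$ small, with $\gamma T<\ep_0$. We add to the first strain the form $\gamma\al^{-1}(\bar u_0-\al\Delta\bar u_0)$, cut off in a small ball around the marked particle. Its gradient is $O(\gamma)$ as long as its deformation is bounded. So it can be included in the continuity argument of Lemma \ref{base}. Let $v_*$ be the sum of these two forms.

The pieces of the first generation have total $L^2$ norm at most $C\sum s_i^2\rho_i^{1/2}\leq C\bar\rho_1^{1/2}$. We take the ball and $\bar\rho_1$ so small that this norm, and $\|\U v_*-\gamma\bar u_0\|_{H^2}$, are much less than $\gamma\ep_0$.

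Section \ref{amplif} requires that $k_j$ exceed an absolute constant, and that $Q_j\geq Q_*(k_j)$ for some increasing function $Q_*$. We take $k_1$ large, then $Q_1$ large, and put $Q_{j+1}=Q_j^{k_j}$. We let $k_{j+1}=k_j+1$ if $Q_{j+1}\geq Q_*(k_j+1)$, and $k_{j+1}=k_j$ otherwise. Then $k_j\to\infty$. By induction, all the lengths of generation $j$ are at least $Q_j^{-C}$, as we used above.

By Proposition \ref{print}(a), the sum of the $C^l$ norms of all the pieces is bounded by
\begin{equation*}
c_l=C_l(Q_1)+C_l\sum_{j\geq1}Q_{j+1}^{\,C(l+1)-k_j}<\infty .
\end{equation*}
Let $\mathcal X$ be the set of the data $\U(v_*+v)$ such that $\|v\|_{C^l}\leq c_l$ for all $l$, and whose distance to $\gamma\bar u_0$ in $H^2$ is at most $\gamma\ep_0/2$. It is a compact set of admissible fields. If some element of $\mathcal X$ has $T^*\leq T$, then its product by $1/\gamma$ proves the theorem.

Suppose on the contrary that $T^*>T$ on $\mathcal X$. By Theorem \ref{local} and compactness, there is $C_*$ such that
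\begin{equation}\label{bound}
|\nabla u|\leq C_*\quad\text{on }[0,T]\times\Om,\quad\text{for all data in }\mathcal X .
\end{equation}

\subsection*{The fixed point.}
Fix a number $J$ of generations. The last one has no turnings and no program. Our unknowns are the initial value of the piece attached to each pulse, and the unknowns of all the tuning equations. They are finite in number. Each piece ranges over the compact convex subset of $C^\infty$ defined by its bounds in $L^2$ and in the spaces $C^l$. Each tuning unknown ranges over a closed ball.

The unknowns determine a datum in $\mathcal X$, hence a solution on $[0,T]$ and the gradients of all the pieces. These depend continuously on the unknowns.

The construction of a pulse requires finitely many inequalities:
\begin{itemize}
\item the condition \eqref{ass};
\item the closeness of its path to the model, in particular \eqref{good} for the levels;
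\item the condition \eqref{cc}, for the last pulse of a turning;
\item the conditions \eqref{err} and \eqref{before} for the preceding program, if $j\geq2$.
\end{itemize}
They bound continuous functions of the unknowns. Our constructions are unchanged if we relax these bounds by a fixed factor. We choose a continuous cutoff with values in $[0,1]$, equal to $1$ when the bounds hold and supported where the relaxed bounds hold.

We map the piece attached to a pulse to this cutoff times the piece constructed in Section \ref{amplif}. We map a tuning unknown $p$ to the projection of $p-\mathcal E$ on its ball, the charts being extended continuously. This defines a continuous map of a compact convex set into itself. By the Schauder--Tychonoff theorem it has a fixed point.

\subsection*{The cutoffs are equal to one.}
At the fixed point, each piece either vanishes or is a multiple, by a factor in $(0,1]$, of a piece whose hypotheses are satisfied. Therefore the upper bounds of Lemma \ref{pulse} and of Proposition \ref{print} hold for all the pieces, before we know anything about the cutoffs.

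In particular Lemma \ref{base} applies, and \eqref{nearlin} holds together with its analogue for the turnings. The other contributions are harmless, for the following reasons.
\begin{itemize}
\item Turnings are negligible at the lengths of the larger levels, because of the gap and of \eqref{P1}.
\item After $t_{j+1}$, the turnings of generation $j$ leave only their tails. These respect hyperbolicity, and are $O(T_{j+1}^{-3})$ near the central times of generation $j+1$.
\item The remainders in Proposition \ref{print}(c), and the pieces before their starting time, have gradients at most $P^{-A}$. This is within the error allowed in Proposition \ref{speed}.
\item During a program these last pieces lie far inside the last pulse. So interior estimates make their seminorms $[\,\cdot\,]_r$ negligible at the lengths of the earlier generations.
\end{itemize}

We now argue by induction on the generations. Suppose that the cutoffs of the generations before $j$ are equal to $1$, and that \eqref{err} and \eqref{before} hold for their programs. Going from large to small lengths, Proposition \ref{speed} and \eqref{nearlin} show that the cutoffs of all the levels of generation $j$ are equal to $1$. If $j<J$, the estimates of Section \ref{control} show the same for its turnings, including the last pulses.

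Hence \eqref{tune} holds. The three kinds of tuning equations then give, one after the other, $\mathcal E=0$. So the outer flow performs the steps of program $j$ with the accuracy of Lemma \ref{step}, which is much better than $1/N_j$.

The actual flow differs from the outer flow by the later generations. Generation $j+1$ is bounded by Proposition \ref{print}(b). The following ones have gradients less than $N_j^{-2}$ by Proposition \ref{print}(a). This gives \eqref{err}.

It remains to prove \eqref{before}. Between $t_j$ and the beginning of $I_j$, the definition of the $\mu_i$ gives $\int\|\nabla u\|_{L^\infty}dt\leq C\log Q_j$. At time $t_j$ the particles of $\mathbb T_A$ lie in the region described by Lemma \ref{labels} for program $j-1$. During that program their differentials between any two times are bounded by $N_{j-1}^C$, and $N_{j-1}\leq Q_{j+1}^2$. Earlier times are covered by the induction. The $C^{1/2}$ norm of $\nabla u$ is also bounded by a power of $Q_{j+1}$. Variation of constants now gives \eqref{before}, and the induction is complete.

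\subsection*{Conclusion.}
All the pulses are present. By Proposition \ref{speed},
\begin{equation*}
|\nabla u(t,0)|\geq\tfrac12\,\bar s_{J+1}\qquad\text{for }t\in I_J .
\end{equation*}
The set $\mathcal X$ and the time $T$ do not depend on $J$, while $\bar s_{J+1}\to\infty$. This contradicts \eqref{bound}, and Theorem \ref{main} is proved.

\end{document}
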